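# The liquid drop atom: spherical minimizers and the exact ionization threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Lu–Otto liquid drop model of an atom for every nuclear charge $Z$ and every volume $V$. The centered ball is the unique minimizer up to an explicit volume $V_c(Z)$, and there is no minimizer beyond it. We show that $V_c(Z)=Z+9(Z/20)^{1/3}-\frac34+O(Z^{-1/3})$. Thus the ionization conjecture is false in this model, which answers a question of Frank, Nam and Van Den Bosch. For molecules, the largest possible excess charge is of order $\sum_j Z_j^{1/3}$.

## 1. Introduction

For $\Omega\subset\mathbb R^3$ of finite volume, let $P(\Omega)$ be its perimeter, $v_\Omega=1_\Omega*|x|^{-1}$, and $D(\Omega)=\frac12\int_\Omega v_\Omega$. We identify sets that differ by a null set. Lu and Otto [LO] introduced the problem

$$
E_Z(V)=\inf_{|\Omega|=V}\mathcal E_Z(\Omega),\qquad \mathcal E_Z(\Omega)=P(\Omega)+D(\Omega)-Z\int_\Omega\frac{dx}{|x|},
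$$

as a sharp interface version of Thomas–Fermi–Dirac–von Weizsäcker (TFDW) theory.

Their motivation was the ionization conjecture: a nucleus of charge $Z$ should bind a charge of at most $Z+C$. This holds in Hartree–Fock theory [S] and in TFDW theory [FNV]. Recent preprints treat TFDW molecules [W] and Schrödinger theory [OA]. For the liquid drop model, the best previous results are as follows.

- Lu and Otto [LO] proved that the centered ball is the minimizer for $V\le Z+c$, with a universal $c>0$. They also proved nonexistence for $V\ge Z+C\max(Z^{2/3},1)$. La Manna [LM] studied the local and global minimality of the ball further.
- Frank, Nam and Van Den Bosch [FNV] proved that existence forces $V\le\min\{2Z+8,\,Z+8+CZ^{1/3}\}$. They left open the ionization conjecture for this model and asked whether the exponent $1/3$ can be improved.
- For $Z=0$, Chodosh and Gianocca [CG] recently proved that balls are the only minimizers for $V\le V_*\approx3.51$, and that there are no minimizers for $V>V_*$.

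Put $r(V)=(3V/4\pi)^{1/3}$. The centered ball of volume $V$ has energy

$$
f_Z(V)=4\pi r(V)^2\Big(1+\frac V5-\frac Z2\Big).
$$

Define

$$
V_c(Z)=5\min_{0<\theta<1}\frac{\theta^{2/3}+(1-\theta)^{2/3}-1+\frac Z2\big(1-(1-\theta)^{2/3}\big)}{1-\theta^{5/3}-(1-\theta)^{5/3}} .
$$

**Theorem 1.** *Let $Z>0$ and $V>0$.*

*(a) If $V\le V_c(Z)$, the centered ball is the unique minimizer of $E_Z(V)$. If $V>V_c(Z)$, there is no minimizer.*

*(b) For all $V$,*
$$E_Z(V)=\min\Big\{f_Z(W)+n\,f_0\Big(\frac{V-W}{n}\Big):\ 0\le W\le V,\ n=1,2,\dots\Big\}.$$

*(c) As $Z\to\infty$,*
$$V_c(Z)=Z+9\Big(\frac Z{20}\Big)^{1/3}-\frac34+O(Z^{-1/3}).$$

In particular, the excess charge is unbounded and the exponent $1/3$ in [FNV] is optimal.

For a molecule, let $\mu=\sum_{j=1}^MZ_j\delta_{x_j}$ with $Z_j>0$, and put $Z=\sum_jZ_j$ and $v_\mu=\mu*|x|^{-1}$. Define $\mathcal E_\mu$ and $E_\mu$ by replacing $Z/|x|$ with $v_\mu$.

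**Theorem 2.** *Suppose all $Z_j\ge1$. If $E_\mu(V)$ has a minimizer, then*
$$V\le Z+C\sum_{j=1}^MZ_j^{1/3},$$
*where $C$ is independent of the number, charges and positions of the nuclei. Conversely, for any given charges $Z_j\ge1$, if the nuclei are sufficiently far apart, there is a minimizer with $V>Z+\sum_jZ_j^{1/3}$.*

**Method.** As in [CG], we integrate the Euler–Lagrange equation against the equilibrium measure and use their capacitary inequality. Their subsequent comparison of capacity with perimeter loses too much when $V-Z$ is large, and here $V-Z$ is unbounded. We add three ingredients.

1. A second variation argument keeps the singular nucleus off the boundary, and this leads to connectedness.
2. We subtract a multiple of the nuclear potential in the capacity estimate. The resulting weighted perimeter is controlled by a calibration and the Coulomb energy.
3. We compare with a reference ball that may be much smaller than the minimizer. Its size is dictated by the evaporation of one droplet.

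## 2. Preliminaries

By rearrangement,

$$
v_F\le C|F|^{2/3},\qquad D(F)\le \frac{3|F|^2}{5\,r(|F|)}, \tag{1}
$$

and the second bound is an equality for balls. Placing two sets far apart gives

$$
E_\mu(V)\le E_\mu(W)+E_0(V-W),\qquad 0\le W\le V. \tag{2}
$$

We also record

$$
f_Z'(U)=\frac{U-Z+2}{r(U)},\qquad f_Z''(U)=\frac{2U+Z-2}{3U\,r(U)}. \tag{3}
$$

The ratio $f_0(m)/m$ has a unique, nondegenerate minimum at $m=5/2$, with value $e_*=9/r(20)$.

By [KMN, Section 4], $E_0(m)=\sum_iE_0(m_i)$ for finitely many $m_i>0$ with sum $m$, where each $E_0(m_i)$ is attained. By [CG], $E_0(m_i)=f_0(m_i)$.

These $m_i$ are equal. Indeed, suppose $a=m_1^{-1/3}\ne b=m_2^{-1/3}$. The condition $f_0'(m_1)=f_0'(m_2)$ reads $a+b=2a^2b^2$, so $ab>1$. Then $a^4+b^4\ge(a+b)(ab)^{3/2}>a+b$, which contradicts $f_0''(m_1)+f_0''(m_2)\ge0$. Hence

$$
E_0(m)=\min_{n\ge1}nf_0(m/n)\ge e_*m, \tag{4}
$$

and $E_0$ is continuous.

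**Lemma 3.** *The function $E_\mu$ is lower semicontinuous. For every $V$ there is $W\in[0,V]$ such that $E_\mu(W)$ is attained and $E_\mu(V)=E_\mu(W)+E_0(V-W)$.*

*Proof.* This is the usual splitting argument; compare [FL]. Suppose $|\Omega_n|\to V$ and $\mathcal E_\mu(\Omega_n)$ converges. By (1) the perimeters are bounded, so a subsequence converges locally to a set $\Omega$.

Choose $R_n\to\infty$ so slowly that $|(\Omega_n\triangle\Omega)\cap B_{R_n+1}|\to0$. Then choose $r_n\in(R_n,R_n+1)$ with $\mathcal H^2(\Omega_n\cap\partial B_{r_n})\to0$. Cutting along this sphere and dropping the repulsion between the two pieces gives
$$\lim\mathcal E_\mu(\Omega_n)\ge\mathcal E_\mu(\Omega)+E_0(V-|\Omega|).$$
Together with (2), this proves both claims. ∎

Below, $H$ is the sum of the principal curvatures for the outer normal $\mathbf n$, and $\mathrm{II}$ is the second fundamental form.

**Lemma 4.** *A minimizer $\Omega$ of $E_\mu(V)$ is a bounded open set with $C^3$ boundary. No nucleus lies on $\partial\Omega$, every component of $\Omega$ contains a nucleus, and for some constant $\lambda$,*

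$$
H+v_\Omega-v_\mu=\lambda\quad\text{on }\partial\Omega. \tag{5}
$$

*Proof.* Constants in this proof may depend on $\Omega$ and $\mu$.

*Away from the nuclei.* Volume-fixing variations supported away from the nuclei [M, Lemma 17.21] give
$$P(\Omega)\le P(F)+\int_{\Omega\triangle F}(C+v_\mu)$$
whenever $\Omega\triangle F$ has small diameter. Taking $F=\Omega\setminus B_t(x)$ shows that $P(\Omega;B_t(x))\le Ct^2$ for all $x$ and $t$.

Let $d(x)=\min\{1,\min_j|x-x_j|\}$. In $B_{d(x)/2}(x)$, the set $\Omega$ is a $(\Lambda,r_0)$-perimeter minimizer with $\Lambda=C/d(x)$ and $r_0=c\,d(x)$. By regularity theory [M, Theorems 21.11, 26.5, 28.1], $\Sigma=\partial\Omega\setminus\{x_1,\dots,x_M\}$ is a $C^{1,\alpha}$ surface, and

$$
\mathcal H^2\big(\Sigma\cap B_{d(x)/2}(x)\big)\ge c\,d(x)^2,\qquad |\Omega\cap B_{d(x)/2}(x)|\ge c\,d(x)^3\qquad(x\in\Sigma). \tag{6}
$$

Thus $\Omega$ is bounded. Equation (5) holds weakly on $\Sigma$, and Schauder theory shows that $\Sigma$ is $C^3$.

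*Near a nucleus.* Say $x_1=0$. The second variation inequality (see [CS, BC]) states that

$$
\int_\Sigma|\mathrm{II}|^2\zeta^2\le\int_\Sigma\Big(|\nabla_\Sigma \zeta|^2+\zeta^2\,\partial_{\mathbf n}(v_\Omega-v_\mu)\Big)+\iint_{\Sigma\times\Sigma}\frac{\zeta(x)\zeta(y)}{|x-y|}
$$

for $\zeta\in C_c^1(\Sigma)$ with $\int_\Sigma \zeta=0$.

Fix a small $r_1>0$. Let $\varphi$ increase from $0$ to $1$ on $[\epsilon,2\epsilon]$ with $|\varphi'|\le 2/\epsilon$, equal $1$ on $[2\epsilon,r_1]$, and decrease to $0$ on $[r_1,2r_1]$. Take $\zeta=\varphi(|x|)$, corrected to have mean zero by a bounded multiple of a fixed bump function supported elsewhere on $\Sigma$.

By the upper area bound, all terms on the right are bounded as $\epsilon\to0$, except possibly the one coming from the nucleus at $0$. By the divergence theorem, that term is
$$Z_1\int_\Sigma\varphi^2\,\frac{x\cdot\mathbf n}{|x|^3}=Z_1\int_\Omega\frac{(\varphi^2)'(|x|)}{|x|^2}\,dx\le4\pi Z_1 .$$
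Hence $\int_{\Sigma\cap B_{r_1}}H^2<\infty$.

On the other hand, (5) gives $H\ge Z_1/(2|x|)$ near $0$. By (6), every $x\in\Sigma$ near $0$ then satisfies $\int_{\Sigma\cap B_{|x|/2}(x)}H^2\ge c$. So $\Sigma$ cannot accumulate at $0$, and $1_\Omega$ is constant near $0$.

*Components.* We use Earnshaw's argument. Suppose a component $\Omega_1$ contains no nucleus, and put $\Omega_0=\Omega\setminus\Omega_1$. Consider the open set of $y$ for which $\overline{\Omega_1}+y$ meets neither $\overline{\Omega_0}$ nor a nucleus, and let $G$ be its component containing $0$. On $G$, the energy of $\Omega_0\cup(\Omega_1+y)$ is harmonic in $y$ and minimal at $0$. It is therefore constant.

Take $y\in\partial G$. The disjoint union $\Omega'=\Omega_0\cup(\Omega_1+y)$ is again a minimizer, and necessarily $P(\Omega')=P(\Omega_0)+P(\Omega_1)$. If the two parts touch at a point, then $\Omega'$ has density one there. By regularity it fills a neighborhood of that point, which contradicts the equality of perimeters. If they do not touch, a nucleus lies on $\partial\Omega'$, which we have excluded. ∎

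**Lemma 5** ([AM], [CG]). *Let $K$ be the closure of a bounded connected $C^3$ open set, with $\mathbb R^3\setminus K$ connected. Let $u$ be harmonic outside $K$, equal to $1$ on $K$, and tend to $0$ at infinity. Then*
$$I:=\frac1{4\pi}\int_{\partial K}|\nabla u|^2\ge1,\qquad \frac1{4\pi}\int_{\partial K}H|\nabla u|\ge4I-2 .$$

*Proof.* The first inequality is [AM, Theorem 1.1] with $\beta=1$. The second is [CG, Lemma 2.1]. We recall its proof to make clear that no equation for $\partial K$ is needed.

The function $|\nabla u|$ is subharmonic. Where $\nabla u\neq0$, Bochner's formula gives $\Delta|\nabla u|\ge|\nabla u|(H^2-2\mathcal K)$, and $\nabla|\nabla u|\cdot\nabla u=H|\nabla u|^2$. Here $H$ and $\mathcal K$ are the mean and Gauss curvatures of the level set. Thus, in the sense of distributions,
$$\operatorname{div}\Big(\nabla|\nabla u|-\frac{4|\nabla u|\nabla u}{u}\Big)\ge|\nabla u|\Big[\Big(H-\frac{2|\nabla u|}u\Big)^2-2\mathcal K\Big].$$
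The sets $\{u>t\}$ and $\{u<t\}$ are connected by the maximum principle, so regular level sets are connected. Integrate over $\{0<u<1\}$. The flux at infinity vanishes, so the coarea formula and Gauss–Bonnet give $\int_{\partial K}(H|\nabla u|-4|\nabla u|^2)\ge-8\pi$. ∎

## 3. A rigidity criterion

In Sections 3–5 there is one nucleus, of charge $Z>0$. By Lemma 4, a minimizer is connected and contains $0$. Under a dilation by $t$, the term $D$ scales as $t^5$ and the other two terms scale as $t^2$. Hence the multiplier in (5) satisfies

$$
3V\lambda=2\mathcal E_Z(\Omega)+3D(\Omega). \tag{7}
$$

**Proposition 6.** *Let $\Omega$ minimize $E_Z(V)$. Let $Z<W\le V$, with $W\ge2$ if $W<V$, and put $L=W-Z+2$. Assume:*

- *(H1) $\lambda\le f_Z'(W)$;*
- *(H2) $\mathcal E_Z(\Omega)\le f_Z(W)+(V-W)f_Z'(W)$;*
- *(H3) $L(L-2)<6W$ if $L\le8$, and $L^3+2L^2-32L<48W$ if $L>8$.*

*Then $V=W$ and $\Omega$ is the centered ball.*

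*Proof.* **Step 0: normalization.** Let $\rho=r(W)$ and $F=\Omega/\rho$. Put
$$\nu=\frac VW-1\ge0,\qquad \ell=\lambda\rho,\qquad y=L-\ell .$$
By (H1) and (3), $y\ge0$. For a radial function $g$, write
$$\langle g\rangle=\frac1{4\pi}\int g\,(1_F-1_{B_1}),$$
so that $\langle1\rangle=\nu/3$. Define
$$p=\frac{P(F)}{4\pi}-1,\qquad \delta=\frac{D(\Omega)-D(B_\rho)}{4\pi\rho^2},\qquad \alpha=\langle|x|^{-1}\rangle,\qquad \varepsilon=p+\delta-Z\alpha .$$
Thus $4\pi\rho^2\varepsilon=\mathcal E_Z(\Omega)-f_Z(W)$. Since $4\pi\rho^2=3W/\rho$, hypothesis (H2) and identity (7) become

$$
\varepsilon\le\frac{\nu L}3,\qquad 2\varepsilon+3\delta=\nu L-(1+\nu)y. \tag{8}
$$

As in [J, LO], we linearize $D$ at the ball. The Coulomb kernel is positive definite, so

$$
\delta\ge W\langle h\rangle,\qquad h(t)=\begin{cases}(3-t^2)/2,&t\le1,\\ 1/t,&t\ge1.\end{cases} \tag{9}
$$

We use the parameters
$$s=\Big(1-\frac8L\Big)_+,\qquad \kappa=\frac{L(1-s)}2\le4,\qquad \gamma=\frac{12\kappa}{L^2},\qquad k=\frac{L-2+4s}{W}.$$
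Hypothesis (H3) says exactly that $k<\gamma$. Also $k>0$ and $(1-k)W=Z-4s$.

If $s=0$, then $k<1$ because $Z>0$. If $s>0$, then $L>8$, so $k<\gamma<3/4$ and $kW>6$. Hence $0<k<1$ in both cases, and

$$
Z-4s>kW/3>2\quad\text{if }s>0. \tag{10}
$$

Finally, let $w(t)=2\min\{1/t,\,s/t^2\}$. We will bound $p-\langle w\rangle$ from below and from above.

**Step 1: the lower bound.** Let $K$ be $\overline F$ with its cavities filled, and let $u$ and $I$ be as in Lemma 5. Then $\partial K\subset\partial F$, with the same outer normal, and $0\in K$.

The equilibrium measure $\sigma=\frac1{4\pi}|\nabla u|\,\mathcal H^2|_{\partial K}$ has potential $1$ on $K$. Therefore
$$\int\frac{d\sigma}{|x|}=1,\qquad\int v_F\,d\sigma=|F| .$$
Write $\mathrm{Cap}$ for the mass of $\sigma$. On $\partial F$, equation (5) reads $H+\rho^3v_F-Z/|x|=\ell$. Integrating against $\sigma$ and using Lemma 5 gives

$$
\ell\,\mathrm{Cap}\ge V-Z-2+4I\ge L+W\nu+\kappa(I-1). \tag{11}
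$$

In particular, $\ell>0$.

Introduce the weighted perimeter
$$J=\frac1{4\pi}\int_{\partial F}\Big(1-\frac s{|x|}\Big)_+^2 .$$
By Cauchy–Schwarz, $\mathrm{Cap}-s=\int(1-s/|x|)\,d\sigma\le\sqrt{IJ}$. Hence
$$\ell\,\mathrm{Cap}\le\ell s+\kappa I+\frac{\ell^2J}{4\kappa}.$$
Combining this with (11) and $L(1-s)=2\kappa$, we obtain
$$\frac{\ell^2J}{4\kappa}\ge\kappa+W\nu+sy .$$
Multiply by $L^2/\ell^2\ge1+2y/L$, and use $s+2\kappa/L=1$ and $\gamma\kappa=3(1-s)^2$. The result is
$$3J\ge3(1-s)^2+\gamma\Big(W\nu+y+\frac{2W}L\nu y\Big).$$

Now consider the bounded vector field
$$X=\Big[1-\Big(1-\frac s{|x|}\Big)_+^2\Big]\frac{x}{|x|}.$$
It satisfies $\operatorname{div}X=w$. Therefore
$$4\pi J=P(F)-\int_{\partial F}|X|\le P(F)-\int_Fw,\qquad \int_{B_1}w=4\pi\big(1-(1-s)^2\big).$$
Thus $J\le(1-s)^2+p-\langle w\rangle$, and

$$
3\big(p-\langle w\rangle\big)\ge\gamma\Big(W\nu+y+\frac{2W}L\nu y\Big). \tag{12}
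$$

**Step 2: the upper bound.** Write $p=\varepsilon-k\delta-(1-k)\delta+Z\alpha$. Eliminate $k\delta$ with the identity in (8), then use the inequality in (8). Apply (9) to $(1-k)\delta$. This gives

$$
3\big(p-\langle w\rangle\big)\le\nu L\Big(1-\frac k3\Big)+k(1+\nu)y-3\langle g\rangle, \tag{13}
$$

where $g(t)=(Z-4s)h(t)-Z/t+w(t)$.

We claim that $g+2s\ge0$ for $t\ge1$ and $g+2s\le0$ for $t\le1$. For $t\ge s$,
$$g(t)+2s=2s\Big(1-\frac1t\Big)^2-(Z-4s)\Big(\frac1t-h(t)\Big).$$
This is nonnegative for $t\ge1$. For $s\le t\le1$ it equals
$$\frac{(1-t)^2}{t}\Big[\frac{2s}t-(Z-4s)\Big(1+\frac t2\Big)\Big].$$
This is nonpositive, trivially if $s=0$ and by (10) if $s>0$. For $0<t\le s$, the function
$$t\,(g(t)+2s)=(Z-4s)\,t\,h(t)+2st+2-Z$$
is increasing and is nonpositive at $t=s$. The claim follows.

Consequently $\langle g+2s\rangle\ge0$, that is, $-3\langle g\rangle\le2s\nu$. Now (13) yields

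$$
3\big(p-\langle w\rangle\big)\le\nu\Big(L+2s-\frac{kL}3\Big)+k(1+\nu)y. \tag{14}
$$

**Step 3: conclusion.** We have $L+2s=kW+2(1-s)=kW+\gamma L/3$. Comparing (12) and (14) therefore gives

$$
0\ge(\gamma-k)\Big[y+\nu\Big(W-\frac L3\Big)\Big]+\Big(\frac{2W}L\gamma-k\Big)\nu y .
$$

If $\nu>0$, then $W\ge2$, so $L<2W$ and the right side is positive. Hence $\nu=0$, and then $y=0$.

Now (8) gives $\varepsilon\le0$ and $2\varepsilon+3\delta=0$, while (1) gives $\delta\le0$. So $\varepsilon=\delta=0$ and $p=Z\alpha$. The isoperimetric inequality gives $p\ge0$. On the other hand $\alpha\le0$, with equality only for $F=B_1$. Thus $F=B_1$. ∎

## 4. Every minimizer is a ball

We now choose the reference volume $W$. For $U\ge4$ put

$$
\Phi(U)=\min\Big\{1+\frac{21}5\Big(\frac U2\Big)^{1/3},\ (54U)^{1/3}\Big\},\qquad \bar\lambda(U)=\frac{\Phi(U)}{r(U)} .
$$

Then $\Phi\ge\Phi(4)=6$. The function $\bar\lambda$ is nonincreasing, and $\bar\lambda>\frac{21}{5r(2)}=\frac12f_0(2)$.

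**Lemma 7 (evaporation).** *Let $|G|=U\ge4$, and suppose*
$$\lambda_G:=\frac{2\mathcal E_Z(G)+3D(G)}{3U}\ge\bar\lambda(U).$$
*Then the dilate $G'$ of $G$ with volume $U-2$ satisfies $\mathcal E_Z(G')+f_0(2)<\mathcal E_Z(G)$.*

*Proof.* Write $R=r(U)$, $\Phi=\Phi(U)$, and $t=(1-m/U)^{1/3}$ for $0\le m\le2$. By scaling and (1),
$$-\frac d{dm}\mathcal E_Z(tG)=\frac1t\Big(\lambda_G-\frac{5D(G)}{3U^2}\,m\Big)\ge\frac1R\Big(1+\frac m{3U}\Big)(\Phi-m).$$
Put $\tau=(U/2)^{1/3}$, so that $f_0(2)=\frac2R\cdot\frac{21}5\tau$. Integration gives
$$\frac R2\big(\mathcal E_Z(G)-\mathcal E_Z(G')-f_0(2)\big)\ge\Phi-1-\frac{21}5\tau+\frac{\Phi-4/3}{6\tau^3}.$$
If $\Phi=1+\frac{21}5\tau$, the right side is positive. Otherwise $\Phi=108^{1/3}\tau>4.76\,\tau$ and $\Phi-\frac43\ge\frac79\Phi>3.6\,\tau$. By the arithmetic–geometric mean inequality, the right side then exceeds
$$0.56\,\tau+0.6\,\tau^{-2}-1\ge3(0.28^2\cdot0.6)^{1/3}-1>0.\qquad∎$$

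**Proposition 8.** *Every minimizer $\Omega$ of $E_Z(V)$ is the centered ball.*

*Proof.* Let $B$ be the centered ball of volume $V$. Suppose first that $V\le Z$. Then $v_B-Z/|x|$ is radially nondecreasing, so both terms on the right of
$$\mathcal E_Z(\Omega)-\mathcal E_Z(B)\ge \big(P(\Omega)-P(B)\big)+\int\Big(v_B-\frac Z{|x|}\Big)(1_\Omega-1_B)$$
are nonnegative. The inequality is strict unless $\Omega=B$, since the Coulomb kernel is positive definite.

Now let $V>Z$. By (3), $f_Z'$ is strictly increasing on $[1,\infty)$ and tends to infinity. Also $f_Z'(4)<\bar\lambda(4)$. So there is a unique $W_0>4$ with $f_Z'(W_0)=\bar\lambda(W_0)$. We apply Proposition 6 with $W=\min\{V,W_0\}$.

*(H1) and (H2) when $V\le W_0$.* Here (H2) follows from minimality. Then (H1) follows from (7) and (1).

*(H1) and (H2) when $V>W_0$.* By minimality, (2), (7) and Lemma 7,
$$\lambda<\bar\lambda(V)\le\bar\lambda(W_0)=f_Z'(W_0).$$
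This is (H1). Lemma 7 also applies to the centered ball of volume $W_0$, and gives $f_Z(W_0-2)+f_0(2)\le f_Z(W_0)$. Write $V=W_0+2n+m$, with $n\ge0$ an integer and $0\le m<2$. Then
$$E_Z(V)\le f_Z(W_0-2+m)+(n+1)f_0(2)\le f_Z(W_0)+(m+2n)f_Z'(W_0).$$
This is (H2).

*(H3).* If $L\le6$, then $L(L-2)\le6(W-Z)<6W$.

If $L>6$, then $4<W\le W_0$, so $f_Z'(W)\le\bar\lambda(W)$, that is, $L\le\Phi(W)$. This gives both
$$6W\ge\frac{L^3}9>L(L-2)$$
and
$$48W\ge96\Big(\frac5{21}\Big)^3(L-1)^3>\frac54(L-1)^3>L^3+2L^2-32L .$$
In the first line we used $(L-3)(L-6)>0$. The last inequality in the second line is equivalent to $L\big[(L-\frac{23}2)^2+\frac{43}4\big]>5$. ∎

## 5. Proof of Theorem 1

**Part (b)** follows from Lemma 3, Proposition 8, (2) and (4).

**Part (a).** Substituting $m=\theta U$ in the formula for $f_Z$ shows that

$$
U\le V_c(Z)\iff f_Z(U)\le f_Z(U-m)+f_0(m)\ \text{ for all }m\in[0,U]. \tag{15}
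$$

If $V>V_c(Z)$, the ball is not a minimizer, by (2) and (15). By Proposition 8 there is then no minimizer.

If $V\le V_c(Z)$, use (15) to absorb the $n$ droplets in (b) into the central ball one at a time. This gives $E_Z(V)=f_Z(V)$. Uniqueness is Proposition 8.

**Part (c).** Let $Z\ge2$, $V=V_c(Z)$, $R=r(V)$ and $L=V-Z+2$. Note that $V\ge V_c(0)\ge V_*>5/2$. By (15) and (3),

$$
\int_0^m\frac{L-x}{r(V-x)}\,dx\le f_0(m)\qquad(0\le m\le V), \tag{16}
$$

with equality at some $m_0\in(0,V)$.

Since $f_Z$ is convex for $Z\ge 2$, we have $e_*\le f_0(m_0)/m_0\le L/R$. In particular $L\ge e_*R>9/2$, so $V>Z$. Taking $m=5/2$ in (16) gives
$$L\le e_*R+\tfrac54 .$$
It follows that $m_0$ is bounded as $Z\to\infty$, and that $R=r(Z)+O(Z^{-1/3})$.

Equality in (16) at $m_0$ now gives
$$L=R\,\frac{f_0(m_0)}{m_0}+\frac{m_0}2+O(R^{-2})\ge e_*R+cR\Big(m_0-\frac52\Big)^2+\frac{m_0}2-\frac{C}{R^{2}}\ge e_*R+\frac54-\frac {C'}R .$$
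Hence $V-Z=e_*r(Z)-\frac34+O(Z^{-1/3})$. Finally, $e_*r(Z)=9(Z/20)^{1/3}$. ∎

## 6. Molecules: proof of Theorem 2

Throughout this section $Z_j\ge1$, and $c$ and $C$ denote universal constants. The plan is to show that the screened potential is bounded, and that all but a bounded amount of volume lies near the set that exactly screens the nuclei.

We use the following standard estimates. If $q\ge0$ and $|\Delta q|\le4\pi$ in $B_{2t}(x)$, then

$$
\sup_{B_t(x)}q\le C(q(x)+t^2),\qquad|\nabla q(x)|\le C(q(x)/t+t). \tag{17}
$$

If the hypotheses hold on all of $\mathbb R^3$, optimizing in $t$ shows that $\sqrt q$ is $C$-Lipschitz.

### 6.1. The screening set

Partial balayage [GS] provides a bounded open set $N$, with $|N|=Z$, such that
$$\phi_0:=v_N-v_\mu<0\ \text{ in }N,\qquad\phi_0=0\ \text{ outside }N.$$

**Lemma 9.** *(i) If $x\notin N$, then $\phi_0\ge-C$ on $B_{1/4}(x)$.*

*(ii) The set $N$ is covered by at most $M$ balls whose radii sum to at most $C\sum_jZ_j^{1/3}$.*

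*Proof.* (i) Let $B=B_{r(1)}(x_j)$. The function $-\phi_0-|x-x_j|^{-1}+v_B$ is superharmonic in $B$ and nonnegative outside $B$. It is therefore nonnegative in $B$, and so $B\subset N$. Since $r(1)>1/2$, the ball $B_{1/2}(x)$ contains no nucleus when $x\notin N$. Apply (17) to $-\phi_0$.

(ii) We claim that for each $x\in N$ there is $t>0$ with $\mu(B_t(x))>t^3/60$. Suppose not. Spread each charge $Z_j$ uniformly over $B_{|x_j-x|/2}(x_j)$, and call the total density $\eta$. At distance $t$ from $x$,
$$\eta\le\mu(B_{2t}(x))/|B_{t/3}|\le1 .$$
By Newton's theorem, its potential satisfies $v_\eta\le v_\mu$, with equality at $x$. The function $v_N-v_\eta$ is superharmonic in $N$ and nonnegative outside $N$, hence nonnegative. Thus $\phi_0(x)\ge0$, a contradiction.

Vitali's lemma now gives disjoint balls $B_{t_i}(y_i)$ with $t_i^3<60\,\mu(B_{t_i}(y_i))$ whose fivefold enlargements cover $N$. Each contains a nucleus, and $\sum_it_i\le60^{1/3}\sum_jZ_j^{1/3}$. ∎

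### 6.2. Removing volume at bounded cost

**Lemma 10.** *There is a universal $C_1$ with the following property. Let $E$ have finite perimeter, let $S\subset E$ be bounded with $|S|\ge C_1$, and let $a\in\{1,2\}$. Then one can remove from $E$ pieces of volumes $m_i$, lying in disjoint balls $B_{1/4}(y_i)$ with $y_i\in S$, such that $a\le\sum_i m_i\le a+1$ and the perimeter increases by at most $C-\sum_i m_i^{2/3}$.*

*Proof.* Fix $y$ and put $m(t)=|E\cap B_t(y)|$. For almost every $t$, the isoperimetric inequality gives

$$
P(E\setminus B_t(y))-P(E)\le2m'(t)-4m(t)^{2/3}. \tag{18}
$$

For a large universal $C_0$, the right side is at most $C_0m-m^{2/3}$ at some such $t\in(\frac18,\frac14)$. Otherwise $2m'>3m^{2/3}+C_0m$ almost everywhere on this interval. That would give $m(\frac3{16})\ge32^{-3}$, and then $m(\frac14)\ge32^{-3}e^{C_0/32}>|B_{1/4}|$.

Take a maximal $\frac18$-separated subset of $S$, and split it into a universally bounded number of $\frac12$-separated subsets. If $C_1$ is large, one of these satisfies $\sum_i|E\cap B_{1/8}(y_i)|\ge2$. Make the above cut at its points one at a time, stopping when the removed volume reaches $a$. Each cut removes volume less than $1$. ∎

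### 6.3. The upper bound

Let $\Omega$ be a minimizer, and put $Q=V-Z$. We may assume $Q\ge C_1$. Set
$$\psi=v_\Omega-v_N,\qquad\phi=v_\Omega-v_\mu=\psi+\phi_0 .$$
By (1), every set $\Omega'$ satisfies

$$
\mathcal E_\mu(\Omega')-\mathcal E_\mu(\Omega)\le P(\Omega')-P(\Omega)+\int\phi\,(1_{\Omega'}-1_\Omega)+C|\Omega'\triangle\Omega|^{5/3}. \tag{19}
$$

If $|\Omega'|\le V$ and $|\Omega'\triangle\Omega|\le5$, then (2) and (19) give

$$
0\le P(\Omega')-P(\Omega)+\int\phi\,(1_{\Omega'}-1_\Omega)+C. \tag{20}
$$

**Step 1: $|\psi|\le C$.** Let $b_\pm=\sup(\pm\psi)$. The functions $\sqrt{b_\pm\mp\psi}$ are $C$-Lipschitz. So if $b_\pm$ is large, then $\pm\psi\ge b_\pm/4$ within distance $1$ of $\{\pm\psi>b_\pm/2\}$.

For $t\ge0$ let $A_t=(\Omega\setminus N)\cap\{\psi>t\}$. The maximum principle on $\{\psi>t\}$ gives

$$
\psi\le t+v_{A_t}. \tag{21}
$$

If $b_+$ is large, (21) and (1) give $|A_{b_+/2}|\ge C_1$. Lemma 10 then removes from $\Omega$ a volume in $[1,2]$. On the removed set, $\phi\ge b_+/4-C$ by Lemma 9(i). Thus (20) gives $b_+\le C$.

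Next take $t=0$ in (21), multiply by $|x|$, and let $|x|\to\infty$. This gives $|A_0|\ge Q\ge C_1$. By Lemma 10 we can remove from $\Omega$ a volume in $[2,3]$, using balls centered in $A_0$. On these balls $\psi\ge-C$ and $\phi\ge-C$.

As in (21), we have $-\psi\le b_-/2+v_{A'}$, where $A'=(N\setminus\Omega)\cap\{\psi<-b_-/2\}$. If $b_-$ is large, then $|A'|\ge C_1$. Lemma 10, applied to $\mathbb R^3\setminus\Omega$, adds to $\Omega$ a volume in $[1,2]$, using balls on which $\phi\le\psi\le-b_-/4$.

For large $b_-$ the two families of balls are disjoint. Making both changes and using (20) gives $b_-\le C$.

**Step 2: little volume lies far from $N$.** Let $N_T=\{x:\operatorname{dist}(x,N)<T\}$. We show that $|\Omega\setminus N_T|<C_1$ for a large universal $T$, using the logarithmic divergence idea of [LO]. The constants below do not depend on $T$.

Suppose $|\Omega\setminus N_T|\ge C_1$. Lemma 10 and (20) give pieces with $\sum m_i\ge1$ and $\sum m_i^{2/3}\le C$. Hence some $x_0\in\Omega\setminus N_T$ satisfies $|\Omega\cap B_{1/4}(x_0)|\ge c$. By Newton's theorem and Step 1,

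$$
\int_0^T\frac{|\Omega\cap B_t(x_0)|}{t^2}\,dt=\psi(x_0)-\frac1{4\pi T^2}\int_{\partial B_T(x_0)}\psi\le C. \tag{22}
$$

In particular, $|\Omega\cap B_t(x_0)|\le Ct$ for $t\le T/2$.

We first show that small volumes can be added near $x_0$ at linear cost. Fix a smooth radial $\chi$ with $1_{B_{1/4}}\le\chi\le1_{B_1}$. Let $Y$ be the smooth vector field, radial about $x_0$, with
$$\operatorname{div}Y=\chi(x-x_0)-T_1^{-3}\chi\big((x-x_0)/T_1\big).$$
It vanishes outside $B_{T_1}(x_0)$. For a large universal $T_1$ and $T\ge2T_1$,
$$\int_\Omega\operatorname{div}Y\ge c-CT_1^{-2}\ge c/2 .$$
Applying (20) to the removal of single unit balls shows that $P(\Omega;B_{T_1}(x_0))\le C$. Therefore the flow of $Y$ can add any volume $m$ below a universal constant, with perimeter change and symmetric difference at most $Cm$.

Now let $z\in\Omega$ with $T_1+1\le|z-x_0|\le T-1$, and put $m(t)=|\Omega\cap B_t(z)|>0$. Suppose $m(\frac12)$ is below a small universal constant. For $t<\frac12$, remove $\Omega\cap B_t(z)$ and restore the volume with the flow. By (18) and (19),
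$$0\le2m'-4m^{2/3}+Cm .$$
So $m'\ge m^{2/3}$, and $m(\frac12)\ge6^{-3}$. In either case, $|\Omega\cap B_{1/2}(z)|\ge c$.

By Lemma 4, the component of $\Omega$ containing $x_0$ contains a nucleus. It therefore meets every sphere $\partial B_t(x_0)$ with $t\le T$. Choosing such a point $z$ on each admissible sphere of integer radius gives
$$|\Omega\cap B_t(x_0)|\ge ct\qquad(2T_1+6\le t\le T).$$
Now (22) yields $\log T\le C$, a contradiction for large $T$.

**Step 3: conclusion.** By Lemma 9(ii) and $M\le\sum_j Z_j^{1/3}$, the set $N_T$ is covered by finitely many balls $B_{R_i}(y_i)$ with $\sum_iR_i\le C\sum_jZ_j^{1/3}$. Outside these balls, the maximum principle gives
$$\psi(x)\le v_{\Omega\setminus N_T}(x)+b_+\sum_i\frac{R_i}{|x-y_i|}.$$
Multiplying by $|x|$ and letting $|x|\to\infty$, we obtain
$$Q\le C_1+b_+\sum_iR_i\le C\sum_jZ_j^{1/3}.$$

### 6.4. Sharpness

Fix $\lambda_0=3/r(1)$, so that $\lambda_0<e_*$. By (1) and (4), $E_\mu(U)\ge e_*U-CZU^{2/3}$. By Lemma 3,
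$$\Gamma_\mu=\min_{U\ge0}\big(E_\mu(U)-\lambda_0U\big)$$
is therefore attained, at volumes bounded independently of the nuclear positions. At any such volume $E_\mu$ has a minimizer, by Lemma 3, (4) and $\lambda_0<e_*$.

Consider first a single nucleus of charge $z\ge1$. By Theorem 1, any optimal volume $U$ also minimizes $f_z(U)-\lambda_0U$. Since $f_z(1)<\lambda_0$, we have $U>0$. Hence $f_z'(U)=\lambda_0$ and $f_z''(U)\ge0$, so $f_z'$ is increasing on $[U,\infty)$ by (3). Since $f_z'(z)=2/r(z)<\lambda_0$, it follows that $U>z$. Thus

$$
U=z+3U^{1/3}-2>z+z^{1/3}. \tag{23}
$$

Now fix the charges, and let the minimal distance $d$ between the nuclei tend to infinity. Testing with a union of centered balls gives $\Gamma_\mu\le\sum_j\Gamma_{Z_j}+o(1)$.

Conversely, let $\Omega$ be optimal for $\Gamma_\mu$. By the coarea formula, we can cut out pieces $\Omega_j=\Omega\cap B_{t_j}(x_j)$, with $t_j\in(d/4,d/3)$, at perimeter cost $O(1/d)$. Each piece feels only $O(1/d)$ attraction from the other nuclei. The remainder contributes at least $-O(1/d)$, by (4). Hence
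$$\Gamma_\mu\ge\sum_j\big(E_{Z_j}(|\Omega_j|)-\lambda_0|\Omega_j|\big)-o(1).$$
So every limit point of $|\Omega_j|$ is an optimal volume for $\Gamma_{Z_j}$. By (23), $|\Omega|>Z+\sum_jZ_j^{1/3}$ for all sufficiently large $d$. ∎
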